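# Symbolic Powers, Minimal Generators, and Codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I$ be an ideal of a regular local ring $(R,\mathfrak m)$ whose minimal primes have codimension at most $c$, where $c\ge 2$. We determine how far one must go in the symbolic filtration of $I$ before no minimal generator of $I^{(n)}$ is left. We prove that $I^{(n+c-1)}\subseteq \mathfrak m I^{(n)}$ for all $n\geq 1$, and that the exponent cannot be lowered for any $n$, any $c$, or in any characteristic. Over every regular local base ring, in particular over $\mathbf C$ and $\mathbf Z_p$, we construct primes $I$ of codimension $c$ with $I^{(n+c-2)}\not\subseteq \mathfrak m I^{(n)}$. In positive characteristic we find such primes among the ideals of monomial curves.

## Introduction

*Definition.* The $n$th *symbolic power* of an ideal $I$ in a Noetherian ring $R$ is the set $I^{(n)}$ of elements whose image in $R_{\mathfrak p}$ lies in $I^nR_{\mathfrak p}$ for every minimal prime $\mathfrak p$ of $I$.

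Let $(R,\mathfrak m)$ be a regular local ring. Eisenbud and Mazur [1997] were led by a question about Hecke algebras to ask whether $I^{(2)}\subseteq\mathfrak mI$. They proved this for several classes of ideals. These include licci ideals that are generically complete intersections, and thus radical perfect ideals of codimension 2. They also found counterexamples of codimension 3 in each positive characteristic. Kurano and Roberts [2000] gave one in mixed characteristic. The assertion for primes in equal characteristic zero became known as the Eisenbud–Mazur conjecture; see Dao et al. [2018] for a survey.

For monomial ideals, and for unmixed quasihomogeneous ideals in characteristic zero, Eisenbud and Mazur obtained the whole chain of containments $I^{(n+1)}\subseteq \mathfrak mI^{(n)}$. For an arbitrary ideal whose minimal primes have codimension at most $c$, the best published substitute that we know is
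$$I^{(n+c)}\subseteq \mathfrak mI^{(n)}.$$
This is a case of theorems of Hochster and Huneke [2007] and Takagi and Yoshida [2008] in equal characteristic, and of Murayama [2021, 2022] in general.

In this paper we find the exact exponent.

**Main Theorem.** *Let $n\ge1$ and $c\ge2$.*

*(a) If $I$ is a proper ideal of a regular local ring $(R,\mathfrak m)$, and all minimal primes of $I$ have codimension at most $c$, then $I^{(n+c-1)}\subseteq\mathfrak mI^{(n)}$.*

*(b) Let $\Lambda$ be any regular local ring, for instance any field. There is a polynomial ring over $\Lambda$ whose localization $(R,\mathfrak m)$ at the origin contains a prime $I$ of codimension $c$ with $I^{(n+c-2)}\not\subseteq\mathfrak mI^{(n)}$.*

*(c) If $\Lambda$ is a field of positive characteristic, the prime in (b) may be taken to be the ideal of a monomial curve in $c+1$ variables.*

Here the *origin* is the ideal generated by the variables and the maximal ideal of $\Lambda$. For $c=2$, parts (b) and (c) are just Nakayama's Lemma, and (a) gives $I^{(n+1)}\subseteq \mathfrak mI^{(n)}$ for all $n$ with no hypothesis of perfection or homogeneity. For $c=3$ and $n=1$, part (b) contradicts the Eisenbud–Mazur conjecture. Part (b) as a whole says that characteristic zero does not improve the general bound at all, whatever $n$ and $c$ may be.

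Section 1 contains one criterion for containment and one for its failure. Part (a) is proved in Section 2, and parts (b) and (c) in Section 3.

Most of the work goes into (b). Euler's relation rules out quasihomogeneous examples in characteristic zero. We therefore build a polynomial whose exponents form a complex of cubes, and which splits into $c-1$ factors along each of many coordinate hyperplanes. Each splitting imposes a linear relation on the coefficients of the members of a certain ideal. Together these relations force the polynomial to be a minimal generator.

This construction uses a great many variables, and we do not show that the resulting rings $R/I$ are Cohen–Macaulay. We have not been able to settle the analogue of (c) in characteristic zero:

**Problem.** Does $\mathbf C[[x_1,\dots,x_{c+1}]]$ contain, for every $c\geq 2$, a prime $I$ of codimension $c$ with $I^{(c-1)}\not\subseteq\mathfrak mI$?

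## 1. Criteria for containment and for its failure

In their treatment of licci ideals, Eisenbud and Mazur tensor with the canonical module and then check a vanishing statement at the minimal primes. Our first criterion follows that plan, using a module of flat dimension one.

**Proposition 1.** *Let $I$ be a proper ideal of a Noetherian local ring $(R,\mathfrak m)$, and let $f\in I^{(n)}$. Let*
$$0\to G\to F\to B\to 0$$
*be an exact sequence of $R$-modules, not necessarily finitely generated, with $F$ free, $G$ flat, $fB=0$ and $\mathfrak mB\ne B$. If $fF_{\mathfrak p}\subseteq I^nG_{\mathfrak p}$ for every minimal prime $\mathfrak p$ of $I$, then $f\in\mathfrak mI^{(n)}$.*

*Proof.* Put $L=I^{(n)}$. The inclusion $R/L\to\bigoplus_{\mathfrak p}R_{\mathfrak p}/I^nR_{\mathfrak p}$ stays injective after tensoring with $G$. Since $fF\subseteq G$, the hypothesis gives $fF\subseteq LG$.

Identify $LF$ with $L\otimes F$. For each $e\in F$, the element $f\otimes e$ then comes from $L\otimes G$. Hence $f\otimes b=0$ in $L\otimes B$ for all $b\in B$. The same holds in the tensor product of vector spaces $L/\mathfrak mL\otimes B/\mathfrak mB$. As $B/\mathfrak mB\neq0$, we conclude that $f\in\mathfrak mL$. ∎

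The second criterion replaces finitely many primary ideals, of any codimension, by a single prime of controlled codimension. The device is the familiar one of passing to a chart of a blowup.

**Proposition 2.** *Let $(R,\mathfrak m)$ be a regular local ring, and let $\mathfrak q_1,\dots,\mathfrak q_s$ be primary ideals with radicals $\mathfrak p_1,\dots,\mathfrak p_s$. Suppose that $f\in R$ and ideals $\mathfrak c_1,\dots,\mathfrak c_s$, each generated by $c$ elements, satisfy the following for some positive integers $M,n$:*

1. *$f\in\mathfrak c_j^M$ and $\mathfrak c_j^n\subseteq\mathfrak q_j$ for all $j$;*
2. *$\mathfrak c_i\not\subseteq\mathfrak p_j$ for $i\ne j$;*
3. *$f\notin\mathfrak m\,(\mathfrak q_1\cap\dots\cap\mathfrak q_s)$.*

*Then $R'=R[w_1,\dots,w_c]_{(\mathfrak m,w)}$, with maximal ideal $\mathfrak m'$, contains a prime $I$ of codimension $c$ such that $I^{(M)}\not\subseteq\mathfrak m'I^{(n)}$. The ring $R'/I$ lies between $R$ and its fraction field.*

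*Proof.* Let $U$ be the complement of $\bigcup\mathfrak p_j$. By (1) and (2), the maximal ideals of $R_U$ are the $\mathfrak p_jR_U$, and the ideals $\mathfrak c_jR_U$ are pairwise comaximal. Use the Chinese Remainder Theorem to choose $a_1,\dots,a_c\in R_U$ that are congruent, for each $j$, to the given generators of $\mathfrak c_j$ modulo $\mathfrak c_j^2R_U$. By Nakayama's Lemma,
$$(a_1,\dots,a_c)R_{\mathfrak p_j}=\mathfrak c_jR_{\mathfrak p_j}\qquad\text{for all } j.$$
This remains true after clearing denominators, so we may take $a_i\in R$. Now $f\in(a)^MR_U$. Thus $\delta f=\Phi(a_1,\dots,a_c)$ for some $\delta\in U$ and some form $\Phi$ of degree $M$ with coefficients in $R$.

Set $b_i=a_i+\delta w_i$. The ring $R_\delta[w]$ is a polynomial ring over $R_\delta$ in the $b_i$. Therefore $I_0=(b)R_\delta[w]\cap R[w]$ is a prime of codimension $c$, with quotient $R[a_1/\delta,\dots,a_c/\delta]$, and
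$$I_0^{(e)}=(b)^eR_\delta[w]\cap R[w]\qquad\text{for all } e.$$
The element $\tilde f=\delta^{-1}\Phi(b)$ lies in $R[w]$, and so in $I_0^{(M)}$.

Setting $w=0$ carries $\tilde f$ to $f$. It carries $I_0^{(n)}$ into $(a)^nR_\delta\cap R$, which is contained in every $\mathfrak q_j$ by (1). In particular $I_0\subseteq(\mathfrak m,w)$, so $I=I_0R'$ is prime. If $\tilde f$ belonged to $\mathfrak m'I^{(n)}$, setting $w=0$ would contradict (3). ∎

## 2. Symbolic powers and big Cohen–Macaulay algebras

The module needed in Proposition 1 is supplied by the following known result. A bar denotes integral closure.

**Briançon–Skoda theorem for big Cohen–Macaulay algebras.** *Every complete Noetherian local domain $(D,\mathfrak n)$ has an algebra $B$ such that:*

- *$\mathfrak nB\ne B$, and every system of parameters of $D$ is a regular sequence on $B$;*
- *if $\mathfrak a\subseteq D$ is generated by $l\ge1$ elements, then $\overline{\mathfrak a^{\,l+j}}\subseteq\mathfrak a^{j+1}B$ for all $j\ge0$.*

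In characteristic $p$ one may take the absolute integral closure $D^+$, by Hochster and Huneke [1992] and [1995, Theorem 7.1]. For equal characteristic zero see Aschenbrenner and Schoutens [2007, 7.7 and Theorem 7.14]. In mixed characteristic one may take the $p$-adic completion of $D^+$. The first property is then due to Bhatt [2020] and Bhatt et al. [2023, Corollary 2.10], and the second to Rodríguez-Villalobos and Schwede [2024, Corollary 5.1].

The idea of combining this theorem with flatness to study symbolic powers goes back to Hochster and Huneke [2002] and was developed by Murayama [2022]. They use big Cohen–Macaulay algebras for $R$. We use one for the hypersurface $R/(f)$, where one parameter fewer is needed. The same gain of one is familiar from the adjoint ideals of Ein and Lazarsfeld [1997].

**Theorem 3.** *Let $I$ be a proper ideal of a regular local ring $(R,\mathfrak m)$. If $c\ge2$ and all minimal primes of $I$ have codimension at most $c$, then $I^{(n+c-1)}\subseteq\mathfrak mI^{(n)}$ for every $n\ge1$.*

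*Proof.* If $I$ is $\mathfrak m$-primary, its symbolic powers are ordinary powers and the assertion is clear. We may therefore assume that the minimal primes of $I$ differ from $\mathfrak m$. Their residue fields are then infinite.

Let $0\neq f\in I^{(n+c-1)}$. Let $D$ be the quotient of $\widehat R$ by a minimal prime of $f$, and choose $B$ as above. Then $fB=0$, and every system of parameters of $R/(f)$ is a regular sequence on $B$. Write $B=F/G$ with $F$ a free $R$-module.

We first show that $G$ is flat, that is, $\operatorname{Tor}_i^R(B,-)=0$ for $i\ge2$. This holds for large $i$, and we use descending induction. It suffices to treat the modules $R/\mathfrak q$ with $\mathfrak q$ a prime of codimension $h\ge1$. By prime avoidance, $\mathfrak q$ contains a regular sequence $y_1,\dots,y_h$ such that $f,y_1,\dots,y_{h-1}$ is also a regular sequence. Since $R/\mathfrak q$ embeds in $R/(y)$, the inductive hypothesis shows that $\operatorname{Tor}_i^R(B,R/\mathfrak q)$ embeds in the Koszul homology
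$$H_i(y_1,\dots,y_h;B)=H_i\big(y_h;\,B/(y_1,\dots,y_{h-1})B\big).$$
This vanishes for $i\ge2$, as required.

Now fix a minimal prime $\mathfrak p$ of $I$, of codimension $h\le c$. Choose $x_1,\dots,x_{h-1}\in I$ generating a reduction of the image of $I$ in the $(h-1)$-dimensional local ring $(R/(f))_{\mathfrak p}$. Let $\mathfrak x=(x_1,\dots,x_{h-1})$, which is zero if $h=1$. From here on we localize all rings and modules at $\mathfrak p$. By Proposition 1 it is enough to prove that $fF\subseteq I^nG$.

The ideal $\mathfrak x$ can be generated by $c-1\ge1$ elements, and integral closure commutes with localization. The Briançon–Skoda property therefore gives
$$I^{c-1+j}F\subseteq G+\mathfrak x^{j+1}F\qquad(j\ge0).\tag{1}$$

The sequence $x_1,\dots,x_{h-1},f$ is regular. So $f$ is a nonzerodivisor on $R/\mathfrak x^j$, and by flatness on $G/\mathfrak x^jG$. Since $f\mathfrak x^jF\subseteq\mathfrak x^jG$, it follows that
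$$G\cap\mathfrak x^jF=\mathfrak x^jG\qquad(j\ge1).\tag{2}$$

We claim that
$$I^{c-1+j}F\subseteq I^jG+\mathfrak x^{j+1}F\qquad(j\ge0).\tag{3}$$
For $j=0$ this is (1). For $j\ge1$, induction lets us write any $v\in I^{c-1+j}F$ as $g+w$ with $g\in I^jG$ and $w\in\mathfrak x^jF$. By (1) and (2),
$$w\in\mathfrak x^jF\cap(G+\mathfrak x^{j+1}F)=\mathfrak x^jG+\mathfrak x^{j+1}F,$$
which proves (3). Taking $j=n$ and using (2) once more, we obtain
$$fF\subseteq G\cap(I^nG+\mathfrak x^{n+1}F)=I^nG+\mathfrak x^{n+1}G=I^nG.\qquad ∎$$

**Remark.** Some authors define symbolic powers by localizing at all associated primes of $I$. The same proof applies with that definition, provided $c$ bounds the codimensions of all those primes.

## 3. Optimality

**Theorem 4.** *Let $\Lambda$ be a regular local ring, and let $n\ge1$ and $c\ge3$. There is a polynomial ring over $\Lambda$ whose localization $(R',\mathfrak m')$ at the origin contains a prime $I$ of codimension $c$ with*
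$$I^{(n+c-2)}\not\subseteq\mathfrak m'I^{(n)}.$$
*Moreover $R'/I$ contains $\Lambda$, and its fraction field is purely transcendental over that of $\Lambda$.*

The proof occupies parts A to C, where we construct the data required by Proposition 2. Throughout this section we put
$$r=c-1\ge2,\qquad M=n+r-1.$$

### A. A complex of cubes

Let $K=3^{r(r+2)}$ and $N=3K(r+3)$. We consider vectors $t=(t_a)$ whose coordinates are indexed by the pairs $a=(i,\alpha)$ with $i\in\mathbf Z/N$ and $1\le\alpha\le r$. We call $i$ the *block* of $a$. Write $|t|_i$ for the sum of the coordinates in block $i$, and $|t|$ for the sum of all coordinates. The *support* of $t$ is the set of blocks in which $t$ has a nonzero coordinate.

An *arc* is a set of consecutive residues $\{i,i+1,\dots,i+l-1\}$ with $0<l<N$; its *start* is $i$. The arc is *short* if $l=r+1$ and *long* if $l=r+2$. The *inner* elements of a long arc $W$ are the $r$ elements other than its two ends. Any short arc contained in $W$ contains all of them.

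Let $S$ be the set of vectors of zeros and ones whose support is a short or a long arc. Let $S_V\subset S$ consist of those with support exactly $V$.

*Definition.* A *cell* is the vertex set $Q$ of an $r$-dimensional face of the unit cube such that:

- $Q\subseteq S$;
- the largest vertex of $Q$ has as its support a long arc, denoted $W(Q)$;
- for some inner element $i$ of $W(Q)$ we have $|t|_i=1$ for all $t\in Q$.

For each cell we fix one such element $i=i(Q)$.

Take indeterminates $u_a$ and write $u^t=\prod u_a^{t_a}$. If the cell $Q$ has smallest vertex $t^0$, and $D(Q)$ is the set of $r$ coordinates that vary on $Q$, we put
$$[Q]=\sum_{t\in Q}(-1)^{|t|}u^t=(-1)^{|t^0|}u^{t^0}\prod_{a\in D(Q)}(1-u_a).$$

The next lemma says that a signed measure of total mass one can be moved around $\mathbf Z/N$ by means of cells. Such measures play a role like that of the "designs" used to bound degrees in the Nullstellensatz from below (Buss [1998]).

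**Lemma 5.** *For each short arc $V$ there is a polynomial $\rho_V\in\mathbf Z[u]$ such that:*

1. *every monomial of $\rho_V$ is $u^t$ for some $t\in S_V$ belonging to a cell;*
2. *the coefficients of $\rho_V$ have sum $1$;*
3. *for any two short arcs $V,V'$, the difference $\rho_V-\rho_{V'}$ is an integral linear combination of the $[Q]$.*

*Proof.* For each block $i$ put
$$\sigma_i=u_{(i,1)},\qquad \beta_i=1-\sigma_i-\prod_{\alpha=1}^r(1-u_{(i,\alpha)}).$$
Then $\beta_i$ is a combination of nonconstant squarefree monomials in block $i$, with coefficient sum zero. The nonzero vertices of the $r$-cube form a connected graph. Hence $\beta_i$ is also an integral combination of *edges* $u^\tau(1-u_a)$, where $u^\tau$ and $u^\tau u_a$ are both nonconstant squarefree monomials in block $i$.

Write $\sigma_E$ and $\beta_E$ for the products over $i\in E$. For any short or long arc $V$ define
$$\rho_V=\sum_{E\subseteq V,\ |E|\le r-1}\beta_E\,\sigma_{V\setminus E}.$$
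Property (2) is clear.

Let $V$ be short, and let $W=V\cup\{i\}$ be either of the two long arcs containing it. If $u^t$ occurs in the summand indexed by $E$, then $t\in S_V$, and $|t|_j=1$ for all $j\in V\setminus E$. Since $|E|<r$, one of these $j$ is an inner element of $W$. Letting the coordinates of block $i$ vary therefore gives a cell containing $t$. This proves (1).

Separating the terms of $\rho_W$ according to whether $i\in E$, we find
$$\rho_V-\rho_W=\sum_{|E|\le r-2}\beta_E\,\sigma_{V\setminus E}\prod_{\alpha=1}^r(1-u_{(i,\alpha)})\;+\sum_{|E|=r-1}\beta_E\,\sigma_{V\setminus E}\,(1-\sigma_i),$$
where $E$ ranges over subsets of $V$. In the first sum expand each $\beta_j$ into monomials, and in the second expand each $\beta_j$ into edges. Every resulting term is an integer multiple of the alternating sum over an $r$-dimensional face contained in $S_V\cup S_W$, whose largest vertex has support $W$. An inner element of $W$ outside $E$ shows that this face is a cell.

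Two short arcs with consecutive starts lie in a common long arc, so (3) follows. ∎

We next pair each cell with a distant short arc. At most $K$ cells have a given long arc $W(Q)$, since $K$ is the number of faces of a cube of dimension $r(r+2)$. Give these cells distinct labels $\kappa(Q)\in\{1,\dots,K\}$. Let $V(Q)$ be the short arc whose start is that of $W(Q)$ plus $(r+3)\kappa(Q)$. It contains no element of $W(Q)$, and neither of the two residues adjacent to $W(Q)$. Put
$$Z(Q)=Q\cup S_{V(Q)}.$$

**Lemma 6.** *If $Q'\ne Q$ are cells, then $Z(Q')$ does not contain $Q$, and $Z(Q')$ does not meet both $Q$ and $S_{V(Q)}$.*

*Proof.* Suppose that $Q\subseteq Z(Q')$. The largest vertex of $Q$ has long support, so it lies in $Q'$. Thus $W(Q)=W(Q')$, and $Q$ is disjoint from $S_{V(Q')}$. It follows that $Q\subseteq Q'$, and so $Q=Q'$.

Suppose next that $t\in Q$ and $t'\in S_{V(Q)}$ both lie in $Z(Q')$. Let $d\in\mathbf Z/N$ be the start of the support of $t'$ minus the start of the support of $t$. Then $d$ is $(r+3)\kappa(Q)$ or $(r+3)\kappa(Q)-1$, so it has a representative in $[2,N/3]$.

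If $t,t'$ both lay in $Q'$, or both in $S_{V(Q')}$, then $d$ would be $0$ or $\pm1$. If $t\in S_{V(Q')}$ and $t'\in Q'$, then $d$ would have a representative in $[-N/3,-2]$. Hence $t\in Q'$ and $t'\in S_{V(Q')}$. Computing $d$ from $Q'$ now gives $\kappa(Q')=\kappa(Q)$. Since $V(Q')=V(Q)$, we also have $W(Q')=W(Q)$. Thus $Q'=Q$. ∎

### B. Linear forms

For a cell $Q$, let $i'$ and $i''$ be the two residues adjacent to $W(Q)$, and define the linear form
$$\nu_Q(t)=|t|_{i(Q)}+|t|_{i'}+|t|_{i''}.$$
It equals $1$ on $Q$ and $0$ on $S_{V(Q)}$.

If $t\in S$ has support meeting $W(Q)$, then $\nu_Q(t)\ge1$. Indeed, either the support contains $i'$ or $i''$, or else it lies inside $W(Q)$ and contains $i(Q)$. Consequently $\nu_Q-t_a$ is nonnegative on $S$ whenever the block of $a$ lies in $W(Q)$.

Let $E_1$ be the set of coordinates that are identically $1$ on $Q$. Let $E_0$ be the set of coordinates that are identically $0$ on $Q$ and whose block is not in $V(Q)$. Put
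$$\zeta_Q=\sum_{a\in E_1}(\nu_Q-t_a)+\sum_{a\in E_0}t_a.$$

**Lemma 7.** *The form $\zeta_Q$ is nonnegative on $S$, and its set of zeros in $S$ is $Z(Q)$.*

*Proof.* Each summand is nonnegative on $S$ and vanishes on $Z(Q)$. Suppose that $t\in S$ and $\zeta_Q(t)=0$. The second sum shows that the support of $t$ lies in $W(Q)\cup V(Q)$. Being an arc, it equals $V(Q)$ or lies in $W(Q)$.

In the latter case $t$ vanishes in every coordinate that is identically $0$ on $Q$. Also $\nu_Q(t)\ge1$, so the first sum forces $t_a=1$ for $a\in E_1$. Thus $t\in Q$. ∎

Introduce one variable $X_\ell$ for each entry $\ell$ of the following list of linear forms, keeping repeated entries:

- $t_a$, for each coordinate $a$;
- $\nu_Q-t_a$, for each cell $Q$ and each $a$ whose block lies in $W(Q)$;
- $r|t|_i$, for each block $i$; we call this variable $y_i$;
- $rM\zeta_Q$, for each cell $Q$; we call this variable $z_Q$.

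Every form on the list is nonnegative on $S$, and
$$\text{every form on the list vanishes on } S_V \text{ for some short arc } V.\tag{4}$$

From now on we identify $u^t$ with the Laurent monomial $\prod_\ell X_\ell^{\ell(t)}$. For $t\in S$ this is a true monomial. Because the forms $t_a$ are on the list, the $u_a$ remain algebraically independent.

Let $(R,\mathfrak m)$ be the localization of $\Lambda[X]$ at the origin. We regard it as a subring of $\Lambda[[X]]$.

### C. Proof of Theorem 4

**The element $f$ and the ideals $\mathfrak c_Q$.** Put
$$g=\sum_{t\in S}(-1)^{|t|}u^t,\qquad g_V=\sum_{t\in S_V}(-1)^{|t|}u^t.$$
Fix a cell $Q$. By Lemma 7,
$$g\equiv[Q]+g_{V(Q)}\pmod{z_Q^M}.$$
We factor each of the two terms on the right into $r$ polynomials.

For $a\in D(Q)$ let $b_a$ be the binomial obtained by multiplying $1-u_a$ by the denominator of $u_a$. Then
$$[Q]=\pm\prod_\ell X_\ell^{\min_Q\ell}\prod_{a\in D(Q)}b_a.$$
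The monomial in front is divisible by $z_{Q'}^{rM}$ whenever $Z(Q')$ misses $Q$. Distributing it among the binomials, we write $[Q]=A_1\cdots A_r$. Here each $A_j$ is a multiple of one of the $b_a$, and is divisible by $z_{Q'}^M$ whenever $Z(Q')$ misses $Q$.

Choose $i\in V(Q)$. The polynomial $g_{V(Q)}$ is divisible by $y_i^r$, and by $z_{Q'}^{rM}$ whenever $Z(Q')$ misses $S_{V(Q)}$. So we may write $g_{V(Q)}=B_1\cdots B_r$, where each $B_j$ is divisible by $y_i$ and by all these $z_{Q'}^M$.

Put
$$C_{Q,j}=A_j+B_j,\qquad \varepsilon_Q=C_{Q,1}\cdots C_{Q,r}-[Q]-g_{V(Q)}.$$
The polynomial $\varepsilon_Q$ is a sum of products, each containing at least one $A_j$ and at least one $B_k$. By Lemma 6, it is divisible by $z_{Q'}^M$ for every cell $Q'\ne Q$.

The corrections for different cells therefore do not interfere with one another. If $f_1=g+\sum_Q\varepsilon_Q$, then for every cell $Q$,
$$f_1\equiv C_{Q,1}\cdots C_{Q,r}\pmod{z_Q^M}.\tag{5}$$

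Define
$$f=f_1^{\,n},\qquad \mathfrak c_Q=(z_Q,\ C_{Q,1},\ C_{Q,2}^{\,n},\dots,\ C_{Q,r}^{\,n})\subseteq R.$$
The ideal $\mathfrak c_Q$ has $r+1=c$ generators. Since $M=n+(r-1)$, the congruence (5) shows that $f\in\mathfrak c_Q^M$.

**The primary ideals $\mathfrak q_Q$.** Let $T_Q$ be the Laurent polynomial ring over $\Lambda$ in those $X_\ell$ for which $\ell$ does not vanish identically on $Q$. Let $\pi_Q:\Lambda[X]\to T_Q$ send the remaining variables to zero. This map kills $z_Q$, and it kills $y_i$ for $i\in V(Q)$, hence each $B_j$. So
$$\pi_Q(f)=[Q]^n,\tag{6}$$
and each $\pi_Q(C_{Q,j})$ is a multiple of $1-u_a$ for some $a\in D(Q)$.

The $u_a$ with $a\in D(Q)$ lie in $T_Q$. They are part of a basis for its group of monomials, since they can replace the variables attached to the forms $t_a$, $a\in D(Q)$. Hence the ideal
$$J_Q=\big((1-u_a)^n:a\in D(Q)\big)\subset T_Q$$
is primary. Set $\mathfrak q_Q=\pi_Q^{-1}(J_Q)R$. We shall see below that $\mathfrak q_Q\ne R$, so that $\mathfrak q_Q$ is primary as well. We have
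$$\mathfrak c_Q^n\subseteq(z_Q,\ C_{Q,1}^{\,n},\dots,C_{Q,r}^{\,n})\subseteq\mathfrak q_Q.$$

If $Q'\ne Q$, Lemmas 6 and 7 show that $\zeta_{Q'}$ does not vanish identically on $Q$. Then $\pi_Q(z_{Q'})$ is a unit, and $z_{Q'}\notin\sqrt{\mathfrak q_Q}$. This gives conditions (1) and (2) of Proposition 2.

**A relation among coefficients.** For $t\in S$ and $h\in R$ define
$$\langle u^t,h\rangle=(-1)^{n|t|}\cdot(\text{coefficient of }u^{nt}\text{ in }h)\in\Lambda,$$
and extend $\mathbf Z$-linearly in the first argument. If $t\in Q$, the monomial $u^{nt}$ involves no variable killed by $\pi_Q$. Thus (6) gives
$$\langle u^t,f\rangle=1\qquad\text{whenever } t\text{ belongs to a cell}.\tag{7}$$
We claim that
$$\langle[Q],h\rangle=0\qquad\text{for all }h\in\mathfrak q_Q.\tag{8}$$

Only finitely many coefficients are involved. After truncating the power series expansion of the inverse of a denominator, we may therefore assume that $h$ is a polynomial with $\pi_Q(h)\in J_Q$.

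Grade $T_Q$ by its group of monomials modulo the subgroup generated by the $u_a$, $a\in D(Q)$. The ideal $J_Q$ is homogeneous for this grading. Let $t^0$ be the smallest vertex of $Q$. The component of $\pi_Q(h)$ in the degree of $u^{nt^0}$ has the form $u^{nt^0}H$. Here $H$ is a Laurent polynomial in the $u_a$, $a\in D(Q)$, and it lies in the ideal generated by the $(1-u_a)^n$.

If $u^e$ occurs in $H$, then $u^{nt^0+e}$ is a true monomial. So every form on our list is nonnegative at $nt^0+e$. For $a\in D(Q)$, the forms $t_a$ and $\nu_Q-t_a$ take there the values $e_a$ and $n-e_a$, because $\nu_Q$ is identically $1$ on $Q$. Hence $H$ is a polynomial of degree at most $n$ in each variable.

Expand $H$ in the products $\prod(1-u_a)^{e_a}$ with $0\le e_a\le n$. Since $H\in J_Q$, each product that occurs has $e_a=n$ for some $a$. Up to sign, $\langle[Q],h\rangle$ is obtained by applying to $H$, in each variable $u_a$, the functional
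$$(\text{constant term})-(-1)^n(\text{coefficient of }u_a^n).$$
This functional kills $(1-u_a)^n$, which proves (8). As $\langle[Q],u^{nt^0}\rangle=\pm1$, we also see that $\mathfrak q_Q\ne R$.

**Conclusion.** Let $J=\bigcap_Q\mathfrak q_Q$. It contains $f$, since $M\ge n$. By (8) and Lemma 5(3), the $\Lambda$-linear map
$$\lambda:J\to\Lambda,\qquad\lambda(h)=\langle\rho_V,h\rangle,$$
does not depend on the short arc $V$. By (7) and the other two parts of Lemma 5, $\lambda(f)=1$.

Given a variable $X_\ell$, use (4) to choose $V$ with $\ell=0$ on $S_V$. No monomial $u^{nt}$ with $t\in S_V$ is divisible by $X_\ell$. Computing $\lambda$ with this $V$, we get $\lambda(X_\ell J)=0$. Hence $\lambda$ carries $\mathfrak mJ$ into the maximal ideal of $\Lambda$, and $f\notin\mathfrak mJ$.

This is condition (3) of Proposition 2. Since $M=n+c-2$, Theorem 4 follows. ∎

Eisenbud and Mazur [1997, Theorem 3] prove the following. If $(R,\mathfrak m)$ is a localization of a polynomial ring over a regular ring $\Lambda$, and $R/I$ is reduced and generically separable over $\Lambda$, then $R/I$ has only trivial evolutions exactly when $I^{(2)}\subseteq\mathfrak mI$. The case $n=1$ of Theorems 3 and 4 therefore has this consequence.

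**Corollary 8.** *Let $\Lambda$ be a regular local ring. An algebra $R/I$ as above has only trivial evolutions if the minimal primes of $I$ have codimension at most $2$. For each $c\ge3$ there is such an algebra, with $I$ prime of codimension $c$, that has a nontrivial evolution. If $\Lambda$ is a discrete valuation ring, this algebra may be taken flat over $\Lambda$.* ∎

### D. Monomial curves

In positive characteristic the Frobenius map lets a single cube do the work of the whole complex, and the dimension can be made as small as possible. The following family proves part (c) of the Main Theorem. For $c=3$, $n=1$ and $q=p$ it is the example of Eisenbud and Mazur, on which it is modeled.

**Example.** Let $k$ be a field of characteristic $p>0$, and let $q\ge M$ be a power of $p$. Put
$$d_a=q^r+q^{r-1}+\dots+q^{r-a}\quad(0\le a\le r),\qquad d=nd_1+d_2+\dots+d_r-d_0.$$
Let $I$ be the kernel of
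$$k[x_0,\dots,x_r,z]\to k[s],\qquad x_a\mapsto s^{d_a},\quad z\mapsto s^{d}.$$
This is a prime of codimension $r+1=c$, homogeneous for the weights $d_a,d$. We show that $I^{(M)}\not\subseteq\mathfrak mI^{(n)}$ at the origin.

The binomials
$$g_0=x_0z-x_1^nx_2\cdots x_r,\qquad g_a=x_a^q-x_0^qx_{a-1}\quad(1\le a\le r)$$
belong to $I$. We have $g_0^q=x_0^qz^q-(x_1^nx_2\cdots x_r)^q$, while $g_1^ng_2\cdots g_r\equiv(x_1^nx_2\cdots x_r)^q$ modulo $x_0^q$. So there is a polynomial $f$ with
$$x_0^qf=g_0^q+g_1^ng_2\cdots g_r\in I^M.$$
Thus $f\in I^{(M)}$. Also $f-z^q$ is homogeneous of positive degree and does not involve $z$, so $f\equiv z^q$ modulo $(x_0,\dots,x_r)$.

It suffices to show that no element of $I^{(n)}$ has a term $z^i$ with $i<q$. For then $\mathfrak mI^{(n)}\subseteq(x_0,\dots,x_r,z^{q+1})$, and this ideal does not contain $f$.

Consider the Laurent monomials of degree zero
$$v=\frac{x_1^nx_2\cdots x_r}{x_0z},\qquad u_a=\frac{x_0^qx_{a-1}}{x_a^q}\quad(1\le a\le r).$$
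In their matrix of exponents, the maximal minor omitting $x_0$ is $\pm q^r$, and the one omitting $x_r$ is $\pm1$ modulo $q$. So they form a basis of the group of all Laurent monomials of degree zero. After the variables are inverted, $I$ is generated by $1-v$ and the $1-u_a$, and its symbolic powers are ordinary powers.

Let $i<q$. A monomial of the same degree as $z^i$ has the form $z^iv^ju_1^{t_1}\cdots u_r^{t_r}$ with $0\le j\le i$. Put $t_{r+1}=0$. The exponents of the $x_a$ are nonnegative, which says that
$$j-qt_a+t_{a+1}\ge0\quad(2\le a\le r),$$
$$nj-qt_1+t_2\ge0,\qquad (q+1)t_1\ge j-q(t_2+\dots+t_r).$$
The first inequalities give $t_r,\dots,t_2\le0$ by descending induction. The other two then give $0\le t_1<n$, and show that $t_1=0$ only for the monomial $z^i$ itself.

Now let $h\in I^{(n)}$ be homogeneous of the same degree as $z^i$. In $h/z^i$ set $v=u_2=\dots=u_r=1$. The result is a polynomial in $u_1$ of degree less than $n$, whose constant term is the coefficient of $z^i$ in $h$. It is divisible by $(1-u_1)^n$, so it is zero. Since $I^{(n)}$ is homogeneous, this completes the proof. ∎
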